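\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathbf e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Leb}{\mathcal L}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\title{Absolutely Continuous Convolutions of Nonlinear Ergodic Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be any ergodic measure of a $C^3$ iterated function system on the line which admits no measurable invariant affine structure. Let $\nu$ be another such measure, or a self-conformal measure, or an Ahlfors--David regular measure. We prove that $\mu*\nu$ is absolutely continuous if $\dim\mu+\dim\nu>1$. No independence, Gibbs property, mixing or separation is assumed. In particular, any two compact Gauss-invariant sets whose dimensions add up to more than one have a sumset of positive Lebesgue measure. The main new ingredient is an orthogonality estimate along lacunary sets of frequencies, which has a power saving although the ergodic theorem has no rate.
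\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\mu,\nu\in\mathcal P(\R)$, and write $\dim\mu=\inf\{\dim_HA:\mu(A)>0\}$ and $S_t(x)=tx$. Marstrand's projection theorem shows that for almost every $t$,
\begin{equation}\label{eq:dim}
\dim\bigl(\mu*(S_t)_\#\nu\bigr)\geq\min\{1,\dim\mu+\dim\nu\},
\end{equation}
and
\begin{equation}\label{eq:ac}
\mu*(S_t)_\#\nu\ll\Leb^1\quad\text{if }\dim\mu+\dim\nu>1 .
\end{equation}
Furstenberg predicted that invariance under non-resonant dynamics can replace the random choice of $t$. His sumset conjecture concerns \emph{all} closed $\times2$- and $\times3$-invariant sets, with no assumption on their structure. Peres and Shmerkin \cite{PS} settled the self-similar case. Hochman and Shmerkin \cite{HS} then proved the conjecture, by establishing \eqref{eq:dim} for arbitrary invariant measures.

The corresponding problem for \eqref{eq:ac} is more delicate. It holds for typical parameters in self-similar families \cite{ShS}, but Nazarov, Peres and Shmerkin \cite{NPS} showed that it can fail for linear systems with independent contraction ratios. Recently Algom, Rodriguez Hertz and Wang \cite{ARW} proved \eqref{eq:ac} for every $t\neq0$ when $\mu$ is a \emph{Bernoulli} measure of a nonlinear system and $\nu$ is self-conformal or Ahlfors--David regular.

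In this paper we pass from Bernoulli measures to general ergodic measures. We first state the result and its consequence for continued fractions, and then the technical theorem behind them.

\subsection{Absolute continuity of convolutions}
Write $Nf=f''/f'$. By an \emph{IFS} we mean a finite or countable family $\{f_a:a\in\mathcal A\}$ of $C^3$ maps of a compact interval $I$ into itself, with non-vanishing derivatives, such that
\[
\sup_a\|Nf_a\|_{C^1}<\infty,\qquad \|f_w'\|_\infty\leq C\rho_+^{\,n}\quad(w\in\mathcal A^n)
\]
for some $\rho_+<1$. Here $f_w=f_{w_1}\circ\dots\circ f_{w_n}$, and we call these the \emph{cylinder maps}. Overlaps are allowed.

Let $P$ be an ergodic measure for the shift $\sigma$ on $\mathcal A^{\Z}$. Put $\omega^+=(\omega_1,\omega_2,\dots)$, and let $x(\omega)$ be the point in $\bigcap_nf_{\omega_1\cdots\omega_n}(I)$. We assume that the entropy $H(\omega_1)$ and the Lyapunov exponent $\chi=-\int\log|f'_{\omega_1}(x(\sigma\omega))|\,dP$ are finite, which is automatic for finite $\mathcal A$. The law $\mu$ of $x(\omega)$ is called an \emph{ergodic measure} of the IFS. Define
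\[
\cN(\omega)=\lim_{n\to\infty}Nf_{\omega_{-n}\cdots\omega_0}(x(\omega)).
\]
We say that $\mu$ is \emph{nonlinear} if $\cN$ is not almost surely equal to a function of $\omega^+$. Geometrically, such a function would be a measurable invariant affine connection.

For a finite IFS which is not $C^2$-conjugate to linear in the sense of \cite{ARW}, every Bernoulli measure with positive weights is nonlinear. For many systems, the Gauss map among them, every ergodic measure of positive dimension is nonlinear. Both facts are proved in Section~\ref{sec:examples}.

We call $\nu\in\mathcal P(\R)$ \emph{uniformly spread} if there is $c>0$ with the following property. For every small $r$, the measure $\nu$ is a countable sum of measures, each supported on an interval of length $r$ and having variance at least $cr^2$ after normalization. This is a variant of uniform perfectness \cite{RS}.

\begin{thm}\label{thm:main}
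Let $\mu$ be a nonlinear ergodic measure of an IFS, and let $\nu\in\mathcal P(\R)$ be compactly supported. Suppose that either
\begin{enumerate}
\item[(i)] $\nu$ is a nonlinear ergodic measure of an IFS; or
\item[(ii)] $\nu$ is exact dimensional and uniformly spread.
\end{enumerate}
If $\dim\mu+\dim\nu>1$, then $\mu*\nu\ll\Leb^1$.
\end{thm}

Case (ii) includes Ahlfors--David regular measures and non-atomic self-conformal measures of finite $C^2$ systems, self-similar ones among them. Thus, at the cost of one more derivative in the first factor, Theorem~\ref{thm:main} contains \cite[Theorem~1.1]{ARW}. Its hypotheses are preserved by $S_t$, so \eqref{eq:ac} holds for every $t\neq0$. In case (i) we may take $\nu=\mu$.

Earlier results on convolutions for nonlinear systems assume some independence, even at the level of dimension. They treat Gibbs measures \cite{HS}, quasi-Bernoulli measures \cite{BKPW}, or a self-conformal factor \cite{Py}. Jordan and Rapaport \cite{JR} obtained dimension results for ergodic measures of homogeneous self-similar systems. The absolute continuity theorems of Jin and Sahlsten \cite{JS1,JS2} concern projections of self-similar measures. We know of no earlier proof of \eqref{eq:ac}, for a prescribed $t$, for general invariant measures.

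The theorem does not cover a second factor which is an arbitrary $\times p$-invariant measure, since such a measure need not be uniformly spread. We also make no claim about the Besov regularity of the density, which \cite{ARW} obtains in the Bernoulli case.

\subsection{Sums of continued fractions}
Let $G(x)=1/x\bmod1$ be the Gauss map, acting on the irrationals in $(0,1)$.

\begin{cor}\label{cor:gauss}
Let $t\neq0$.
\begin{enumerate}
\item If $\mu,\nu$ are ergodic $G$-invariant measures with finite Lyapunov exponents and $\dim\mu+\dim\nu>1$, then $\mu*(S_t)_\#\nu\ll\Leb^1$.
\item Let $X$ be a compact set of irrationals with $G(X)\subset X$. Let $Y$ be another such set, or the support of an Ahlfors--David regular measure. If $\dim_HX+\dim_HY>1$, then $\Leb^1(X+tY)>0$.
\end{enumerate}
\end{cor}

Part (2) is the positive measure form of Furstenberg's sumset problem for the Gauss map. It cannot be obtained by passing to a subsystem of finite type: $X$ may be minimal, and so contain no periodic orbit.

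\subsection{The main technical theorem}
A finite set of integers is a \emph{$t$-tree} if it can be written as $\{j_S\}$, indexed by distinct sets $S\subset\Z_{\geq0}$ with $|S|\leq t$, so that
\[
2^{n-1}\leq|j_S-j_{S'}|\leq2^{n+1},\qquad n=\max(S\triangle S'),\quad S\neq S'.
\]
A set $\Lambda\subset\Z$ is \emph{$t$-lacunary} if each of its finite subsets is a union of at most $e^t$ $t$-trees. Examples are any set with at most $e^t$ elements, and the set of sums of at most $t$ distinct powers of $4$.

For $R$ a power of two, let $\cD_R$ be the family of dyadic intervals of length $1/R$. The letter $B$ will denote an interval, and $|B|$ its length.

\begin{thm}\label{thm:tech}
Let $\mu$ be a nonlinear ergodic measure and let $\nu\in\mathcal P(\R)$ be compactly supported. Let $1-\dim\mu<d'\leq1$ and $A\geq1$. Suppose that for each $0<\epsilon<1$ there is a measure $\nu_0\leq\nu$ of mass at least $1-\epsilon$ whose restrictions $\nu_J=\nu_0|_J$ satisfy the following for all large powers of two $R$.

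\smallskip\noindent\textup{(A) Local dimension.} For $1\leq U\leq R$,
\[
\sum_{J\in\cD_R}\ \sup_{|B|=1/(RU)}\nu_J(B)\leq R^\epsilon U^{-d'} .
\]
\noindent\textup{(B) Lacunary local spectrum.} For each $\alpha\in[\epsilon,1]$ there are $(A\alpha\log R)$-lacunary sets $\Lambda_J$ such that
\[
\sum_{J\in\cD_R}\ \sup_{j\notin\Lambda_J}\ \sup_{|\xi-jR|\leq R}|\widehat{\nu_J}(\xi)|\leq R^{-\alpha}.
\]
Then $\mu*\nu\ll\Leb^1$.
\end{thm}

We outline the proof. The criterion of \cite{ARW} needs equidistribution at an exponential rate, which there comes from a spectral gap. For an ergodic measure we have only a one-sided substitute. After a small mass is discarded, $\mu$ is bounded by $e^{o(L)}$ times a measure $\tilde\mu$ whose digits begin with a bounded number of independent blocks, each contracting by about $e^{-L}$. This bound applies only to nonnegative integrands, and says nothing about the later digits. So we must arrange that every integral against $\mu$ is that of a square, and that arbitrarily high frequencies are handled by blocks of one fixed length.

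The second point is Proposition~\ref{prop:key}. The Cauchy--Schwarz inequality replaces an oscillatory integral by the integral of a square, to which we apply the one-sided bound with blocks ten times as long. Expanding the square gives integrals of the original kind, because nonlinearity keeps most phases from cancelling. Each step takes a square root of a gain whose exponent is ten times larger, so a downward induction closes. The argument handles a whole lacunary family at once, in the $\ell^2$ norm. This is needed because Cantor measures have infinitely many large Fourier coefficients.

We then approximate each $\nu_J$ by the part of its Fourier transform lying over $\Lambda_J$. The difference of two successive approximations has lacunary spectrum and small local Fourier transform. We show that its convolution with the retained part of $\mu$ has $L^1$ norm $O(R^{-c})$, which is summable. The hypothesis $\dim\mu+d'>1$ enters only in this last step.

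\subsection{Organization}
Section~\ref{sec:prelim} constructs the independent blocks, and Section~\ref{sec:osc} proves oscillatory estimates for them. Section~\ref{sec:lac} contains the downward induction. Theorem~\ref{thm:tech} is proved in Section~\ref{sec:tech}, Theorem~\ref{thm:main} in Section~\ref{sec:conv}, and Corollary~\ref{cor:gauss} in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
After translating the two measures and rescaling both by the same factor, we may assume that $0\in I\subset[0,1]$ for each IFS involved. We often write $fg$ for $f\circ g$. The chain rule
\begin{equation}\label{eq:chain}
N(fg)=Ng+g'\cdot(Nf)\circ g
\end{equation}
gives a constant $C_0\geq1$ such that $|Nf_w|\leq C_0$ and $|(Nf_w)'|\leq C_0$ for all $w$. In particular $|f_w'(x)|\leq e^{C_0}|f_w'(y)|$. It also gives
\begin{equation}\label{eq:Ninv}
\cN(\omega)=Nf_{\omega_0}(x(\omega))+f_{\omega_0}'(x(\omega))\,\cN(\sigma^{-1}\omega).
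\end{equation}

Put $\ee(t)=e^{2\pi it}$ and $\widehat\eta(\xi)=\int\ee(\xi x)\,d\eta(x)$. The operator $m(D)$ multiplies $\ee(\xi\,\cdot)$ by $m(\xi)$, so that $\widehat\eta(D)\phi(x)=\int\phi(x+y)\,d\eta(y)$. The \emph{spectrum} of a function is its frequency support. By Plancherel's theorem, every complex measure $\eta$ satisfies
\begin{equation}\label{eq:L2}
\int_{|\xi|\leq V}|\widehat\eta|^2\lesssim V\|\eta\|\sup_{|B|=1/V}|\eta|(B).
\end{equation}
Until the end of Section~\ref{sec:tech}, $\mu$ is a nonlinear ergodic measure and $0<d<\dim\mu$.

\subsection{The nonlinearity has positive dimension}
Let $P_\omega$ be the conditional measure of $P$ given $\omega^+$. Put
\[
b_r(\omega)=P_\omega\{\omega':|\cN(\omega')-\cN(\omega)|\leq r\}.
\]

\begin{lemma}\label{lem:LY}
There is $0<\gamma<1$ such that, almost surely, $b_r(\omega)\leq r^{2\gamma}$ for all small $r$.
\end{lemma}

\begin{proof}
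We use the argument of Ledrappier--Young \cite{LY}, in the form given by Feng--Hu \cite{FH}. For $0<r\leq\infty$ let
\[
q_r(\omega)=P_\omega\bigl(\omega_0'=\omega_0\ \big|\ |\cN(\omega')-\cN(\omega)|\leq r\bigr).
\]
By \eqref{eq:Ninv}, we have $b_r(\omega)q_r(\omega)=q_\infty(\omega)\,b_{r'}(\sigma^{-1}\omega)$, where $r'=r/|f'_{\omega_0}(x(\omega))|$. Put $r_n(\omega)=2C_0|f'_{\omega_{-n+1}\cdots\omega_0}(x(\omega))|$ and $g_n=\log(q_\infty/q_{r_n})$. Since $b_{2C_0}=1$,
\[
\log b_{r_n}(\omega)=\sum_{i<n}g_{n-i}(\sigma^{-i}\omega).
\]
By the Besicovitch differentiation theorem, $q_r\to P(\omega_0\mid\omega^+,\cN)$ almost surely as $r\to0$. The maximal inequality gives $P(\omega_0=a,\ \inf_rq_r<\lambda)\lesssim\min\{P(\omega_0=a),\lambda\}$. As $H(\omega_0)<\infty$, it follows that $\sup_n|g_n|$ is integrable. Maker's ergodic theorem \cite{Ma} now shows that $-\frac1n\log b_{r_n}$ converges to the conditional mutual information $\mathcal I=I(\omega_0;\cN\mid\omega^+)$. Since $-\frac1n\log r_n\to\chi$, it remains to prove $\mathcal I>0$.

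Given $(\omega_l)_{l>-i}$, the numbers $\cN(\omega)$ and $\cN(\sigma^{-i}\omega)$ determine each other. Hence $I(\omega_{-n+1},\dots,\omega_0;\cN\mid\omega^+)=n\mathcal I$. If $\mathcal I=0$, then $\cN$ is conditionally independent of the whole past given $\omega^+$. It is then a function of $\omega^+$, contrary to assumption.
\end{proof}

\subsection{Domination by independent blocks}
Comparison of an ergodic measure with Bernoulli measures on long words is a standard device; see for example \cite{JR}. We need a form in which one discarded set serves all word lengths.

\begin{proposition}\label{prop:blocks}
For each $\epsilon>0$ there are measures $\mu_s\leq\mu$, $s\geq0$, with $\|\mu_0\|\geq1-\epsilon$, and for every large $L$ a random cylinder map $f$, such that
\begin{align}
&\mu_s\leq e^{\epsilon L}\,\E f_\#\mu_{s+L}&&(0\leq s\leq L/\epsilon),\label{G0}\\
&e^{-(1+\epsilon)L}\leq|f'|\leq e^{-L},\label{G1}\\
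&\PP(f(x)\in B)\leq e^{\epsilon L}|B|^d&&(x\in I,\ |B|\geq e^{-L}),\label{G2}\\
&\PP(Nf(x)\in B)\leq e^{\epsilon L}|B|^\gamma&&(x\in I,\ |B|\geq e^{-L}).\label{G3}
\end{align}
\end{proposition}

\begin{proof}
Let $\delta$ be much smaller than $\epsilon$, and let $h$ be the entropy of $P$. Use Lemma~\ref{lem:LY} and the Shannon--McMillan--Breiman theorem to choose a set $F$ of positive measure and a constant $C$ such that, for $\omega\in F$ and all $r,n$,
\[
\mu(B(x(\omega),r))\leq Cr^d,\qquad b_r(\omega)\leq Cr^{2\gamma},\qquad P[\omega_1\cdots\omega_n]\geq C^{-1}e^{-(h+\delta)n}.
\]
Consider the three integrable functions
\[
-\log|f'_{\omega_1}(x(\sigma\omega))|,\qquad-\log P[\omega_1],\qquad-\log P(\omega_1\mid\omega_2,\omega_3,\dots).
\]
Let $\mathcal G_\ell$ be the set of $\omega$ with two properties. First, all Birkhoff sums of these functions of length at most $\ell$ are within $\delta\ell$ of their means. Second, each subinterval of $[0,\ell]$ of length $\delta\ell$ contains an $i$ with $\sigma^i\omega\in F$. By the ergodic theorem, almost surely $\sigma^j\omega\in\mathcal G_\ell$ for all large $\ell$ and all $0\leq j\leq\ell/\delta$.

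Put $\ell=\lceil L/(\chi-2\delta)\rceil$, and let $f=f_{\omega_1\cdots\omega_\ell}$ with $\omega$ distributed according to $P(\,\cdot\mid\mathcal G_\ell)$. Then \eqref{G1} holds.

Each $\omega\in\mathcal G_\ell$ visits $F$ at some time $i\leq\delta\ell$. The prefix $u=\omega_1\cdots\omega_i$ satisfies $\prod_lP[u_l]\geq e^{-O(\delta\ell)}$ and $|f_u'|\geq e^{-O(\delta\ell)}$. In particular there are only $e^{O(\delta\ell)}$ such prefixes. If $f(x)\in B$, then $x(\sigma^i\omega)\in f_u^{-1}(3B)$. Summing over $u$ and using the first property of $F$ gives \eqref{G2}. The third property of $F$ shows that at most $e^{h\ell+O(\delta\ell)}$ words $\omega_1\cdots\omega_\ell$ occur in $\mathcal G_\ell$.

For \eqref{G3} we may write $|B|=e^{-2\chi m}$ with $0\leq m\leq\ell/2$. Choose a visit $i\in[\ell-m-\delta\ell,\ell-m]$ to $F$, and split $\omega_1\cdots\omega_\ell=uv$ with $|u|=i$. By \eqref{eq:chain},
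\[
Nf(x)=Nf_v(x)+f_v'(x)\bigl(\cN(\sigma^i\omega)+O(\|f_u'\|_\infty+\|f_v'\|_\infty)\bigr).
\]
Here $|f_v'|=|B|^{1/2}e^{O(\delta\ell)}$ and $|f_u'|\leq|B|^{1/2}e^{O(\delta\ell)}$. Given $(\sigma^i\omega)^+$, the event $Nf(x)\in B$ therefore confines $\cN(\sigma^i\omega)$ to an interval of length $|B|^{1/2}e^{O(\delta\ell)}$. Summing over $i$ and using the second property of $F$ gives \eqref{G3}.

Call $w\in\mathcal A^\ell$ \emph{light} if $P([w]\cap\mathcal G_\ell)<e^{-h\ell-C'\delta\ell}$. For a large constant $C'$, light words account for measure at most $e^{-\delta\ell}$ in $\mathcal G_\ell$. By Borel--Cantelli there are $\ell_0$ and a compact set $E$ with $P(E)\geq1-\epsilon$ such that, for $\omega\in E$, $\ell\geq\ell_0$ and $0\leq j\leq\ell/\delta$, the point $\sigma^j\omega$ lies in $\mathcal G_\ell$ and does not begin with a light word. Put
\[
E_s=\{(\sigma^j\omega)^+:\omega\in E,\ 0\leq j\leq2s/\chi\},\qquad \mu_s=x_\#\bigl(P|_{\{\omega^+\in E_s\}}\bigr).
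\]
Suppose that $s\leq L/\epsilon$, $|w|=\ell$ and $w\zeta\in E_s$. Then $\zeta\in E_{s+L}$, and
\[
P(w\mid\zeta)\leq e^{-h\ell+\delta\ell}\leq e^{O(\delta\ell)}P([w]\mid\mathcal G_\ell).
\]
This proves \eqref{G0}.
\end{proof}

We call $f$ a \emph{block} of length $L$, and write $f^{[k]}$ for a composition of $k$ independent blocks. Iterating \eqref{G0}, and using \eqref{G1} and \eqref{G2} one block at a time, we obtain
\begin{align}
&\mu_s\leq e^{k\epsilon L}\,\E f^{[k]}_\#\mu_{s+kL}&&(s+kL\leq L/\epsilon),\label{eq:dom}\\
&\PP(f^{[k]}(x)\in B)\leq e^{3k\epsilon L}|B|^d&&(|B|\geq e^{-kL}).\label{eq:frost}
\end{align}

\smallskip\noindent\textbf{Convention.}
The constants $c_1,\dots,c_4\in(0,1)$ and the integers $k_1,\dots,k_4$ below depend only on $d$ and $\gamma$. In particular they do not depend on $\epsilon$. Each statement about blocks holds when $\epsilon$ is small in terms of its other fixed parameters, such as $k$, and $L$ is then large. Implicit constants never depend on $L$.

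\section{Oscillatory estimates for independent blocks}\label{sec:osc}

A \emph{phase} is a real function $\psi\in C^2(I)$ with $\psi'\neq0$ and $|N\psi|\leq C_0+1$. Its \emph{size} is $\log|\psi'(0)|$. If $g$ is a cylinder map with $|g'|\leq e^{-L}$, then \eqref{eq:chain} shows that
\begin{equation}\label{eq:restore}
|N\psi|\leq e^L\text{ on }g(I)\quad\Longrightarrow\quad\psi g\text{ is a phase}.
\end{equation}

\subsection{Non-concentration of derivatives}

\begin{lemma}\label{lem:nc}
Let $c_1=\gamma d/16$. For every phase $\psi$, every $x\in I$ and $|B|\geq e^{-L}$,
\[
\PP\bigl(\log|(\psi f^{[2]})'(x)|\in B\bigr)\lesssim e^{\epsilon L}|B|^{c_1}.
\]
\end{lemma}

\begin{proof}
We may assume $|B|\leq1$. Write $f^{[2]}=f_1f_2$, $y=f_2(x)$ and $u=\log|(\psi f_1)'|$. The event is $u(y)+\log|f_2'(x)|\in B$, and $u'=Nf_1+O(e^{-L})$.

Partition $I$ into $O(1/r)$ intervals of length at most $r=|B|^{d/4}$. Let $\tilde f_1$ be an independent copy of $f_1$. Let $\tilde f_2$ be a copy of $f_2$ which is conditionally independent of it, given the interval containing $y$. By two applications of Cauchy--Schwarz, the fourth power of our probability is at most the probability that the event holds for all four combinations. In that case
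\[
|(u-\tilde u)(y)-(u-\tilde u)(\tilde y)|\leq2|B|.
\]
So either $|y-\tilde y|\leq|B|^{1/2}$ or, by the mean value theorem, $|Nf_1(y)-N\tilde f_1(y)|\lesssim r$. By \eqref{G2} and \eqref{G3}, these events have probabilities $\lesssim r^{-1}e^{\epsilon L}|B|^{d/2}$ and $\lesssim e^{\epsilon L}r^\gamma$.
\end{proof}

\begin{lemma}\label{lem:res}
Let $\psi,\tilde\psi$ be phases, and let $n$ be the larger of their sizes. Let $g$ be a cylinder map with $|g'|\leq e^{-L}$, and let $f,\tilde f$ be independent copies of $f^{[2]}$. Outside an event of probability at most $e^{-c_1L/3}$, which we call \emph{resonance}, $(\psi f-\tilde\psi\tilde f)\circ g$ is a phase with size between $n+\log|g'(0)|-3L$ and $n$.
\end{lemma}

\begin{proof}
Define resonance to mean that $\log|(\psi f)'|$ and $\log|(\tilde\psi\tilde f)'|$ differ by less than $e^{-L/2}$ at $g(0)$. Lemma~\ref{lem:nc} bounds its probability. Otherwise they differ by at least $\frac12e^{-L/2}$ throughout $g(I)$. On that interval $|(\psi f-\tilde\psi\tilde f)'|$ is then at least $\frac14e^{-L/2}$ times the larger of $|(\psi f)'|$ and $|(\tilde\psi\tilde f)'|$. Now apply \eqref{eq:restore} and \eqref{G1}.
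\end{proof}

\subsection{Fourier decay}
We use Bourgain's exponential sum estimate \cite{Bo}, in the form of \cite[Proposition~3.2]{BD}.

\begin{thm}[Bourgain]\label{thm:bourgain}
For every $\beta>0$ there are $m\geq1$ and $\beta'>0$ with the following property. Let $|T|\geq1$, and let $\lambda_1,\dots,\lambda_m$ be measures on $[1/2,1]$ of mass at most one, with $\lambda_i(B)\leq|B|^\beta$ whenever $|B|\geq1/|T|$. Then
\[
\Bigl|\int\ee(Tz_1\cdots z_m)\,d\lambda_1\cdots d\lambda_m\Bigr|\lesssim|T|^{-\beta'}.
\]
\end{thm}

The next proof follows Bourgain and Dyatlov \cite{BD}; see also \cite{SaS}. We include it because we need an exponent independent of $\epsilon$.

\begin{lemma}\label{lem:decay}
There are $k_1,c_2$ such that, for every $k$, every $x\in I$ and every phase $\psi$ with size in $[k_1L,kL]$,
\[
\bigl|\E\,\ee(\psi f^{[k]}(x))\bigr|\leq e^{-c_2L}.
\]
\end{lemma}

\begin{proof}
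Take $m,\beta'$ from Theorem~\ref{thm:bourgain} with $\beta=c_1/5$, and put $k_1=8m+5$. Let $n$ be the size of $\psi$, and choose $j$ with $3L\leq n-jL<4L$. Group the first $j$ blocks as $F=g_0h_1g_1\cdots h_mg_m$, where for $i\geq1$ the map $h_i$ has two blocks and $g_i$ has six. Let $z$ be the image of $x$ under the remaining blocks, and let $\tilde z$ be an independent copy. The square of the left side is at most $\E\,\ee(\psi F(z)-\psi F(\tilde z))$.

By \eqref{G2} we may discard the event $|z-\tilde z|\leq e^{-L}$, at a cost $O(e^{(\epsilon-d)L})$. Condition on $z,\tilde z$ and all $g_i$. The variables
\[
\zeta_1=(\psi g_0h_1)'(g_1(0)),\qquad\zeta_i=(g_{i-1}h_i)'(g_i(0))\quad(2\leq i\leq m)
\]
are then independent. By the mean value theorem,
\[
\psi F(z)-\psi F(\tilde z)=(1+O(e^{-6L}))\,(g_m(z)-g_m(\tilde z))\,\zeta_1\cdots\zeta_m .
\]
This has modulus between $e^{3L/2}$ and $O(e^{4L})$, so dropping the first factor costs $O(e^{-2L})$.

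Split the law of each $\zeta_i$ into $O(L)$ pieces by sign and dyadic size, and rescale each piece to $[1/2,1]$. Every resulting frequency $T$ satisfies $e^L\leq|T|\leq e^{5L}$. By Lemma~\ref{lem:nc}, each piece multiplied by $e^{-2\epsilon L}$ satisfies the hypothesis of Theorem~\ref{thm:bourgain}. Their total contribution is $\lesssim L^me^{2m\epsilon L-\beta'L}$.
\end{proof}

\begin{lemma}\label{lem:dilation}
Let $k_2=k_1+3$. For every $k$ there is $k'=O(k^2)$, with a constant depending only on $d,\gamma$, such that for every cylinder map $g$, every $x\in I$ and $|B|\geq e^{-kL}$,
\[
\PP\bigl(\log|(gf^{[k']})'(x)|\in B\bigr)\leq e^{k_2L}|B|.
\]
\end{lemma}

\begin{proof}
We first find $c=c(d,\gamma)>0$ such that, uniformly in $g$ and $x$,
\begin{equation}\label{eq:dolg}
\bigl|\E\,\ee\bigl(b\log|(gf^{[k+2]})'(x)|\bigr)\bigr|\leq e^{-cL}\qquad(e^{(k_1+2)L}\leq|b|\leq e^{kL}).
\end{equation}
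Write $f^{[k+2]}=f_1f_2f^{[k]}$ and $u=\log|(gf_1)'|$. Define $\tilde u$ from an independent copy of $f_1$. By Cauchy--Schwarz, the square of the left side is at most $\E\,\ee(\psi f^{[k]}(x))$, where $\psi=b(u-\tilde u)\circ f_2$. We have $u'=Nf_1+O(e^{-L})$ and $|u''|\leq C_0$. By \eqref{G3}, outside an event of probability $O(e^{(\epsilon-\gamma/2)L})$ we have $|u'-\tilde u'|\geq e^{-L/2}$ on $f_2(I)$. Then $\psi$ is a phase with size in $[k_1L,kL]$, and Lemma~\ref{lem:decay} gives \eqref{eq:dolg}.

Let $q=\lceil k/c\rceil$ and $f^{[k']}=h_1g_1\cdots h_qg_q$, where $h_i$ has $k+2$ blocks and $g_i$ has $k+1$. Put $g_0=g$ and condition on the $g_i$. Up to a constant and an error of at most $e^{-kL}$, our random variable equals the sum of independent terms
\[
Z=\sum_{i=1}^q\log|(g_{i-1}h_i)'(g_i(0))|.
\]
In the range of \eqref{eq:dolg} we have $|\E\,\ee(bZ)|\leq e^{-kL}$. Esseen's inequality gives
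\[
\PP(Z\in B)\lesssim|B|\int_{|b|\leq1/|B|}|\E\,\ee(bZ)|\,db\lesssim e^{(k_1+2)L}|B|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:base}
Let $k_3=k_1+5$. There is $c_3$ such that, for $2\leq j\leq k$, $s\leq kL$ and every phase $\psi$ with size in $[k_3L,kL]$,
\[
\Bigl|\E\int\ee(\psi f^{[j]})\,d\mu_s\Bigr|\leq e^{-c_3L}.
\]
\end{lemma}

\begin{proof}
Let $f$ consist of the first two blocks. The square of the left side is at most the integral of $|\E_f\,\ee(\psi f)|^2$ against $\E f^{[j-2]}_\#\mu_s$. This integrand is nonnegative, so \eqref{eq:dom} lets us append $k+1$ more blocks. Expanding the square gives the bound
\[
e^{(k+1)\epsilon L}\sup_x\E\,\ee\bigl((\psi f-\psi\tilde f)\,gf^{[k]}(x)\bigr),
\]
where $g$ is one block. Apply Lemma~\ref{lem:res} and then Lemma~\ref{lem:decay}.
\end{proof}

\section{Orthogonality along lacunary sets}\label{sec:lac}

We now remove the upper bound on the size in Lemma~\ref{lem:base}, and replace the single phase by a lacunary family.

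\subsection{Trees of functions}
A \emph{$(t,Q)$-tree} is a finite family $(\psi_S)$ of real $C^2$ functions on $I$, indexed by distinct sets $S\subset\Z$ with $|S|\leq t$, such that for $S\neq S'$ and $n=\max(S\triangle S')$,
\[
Q^{-1}2^n\leq|\psi_S'-\psi_{S'}'|\leq Q2^n,\qquad|\psi_S''-\psi_{S'}''|\leq Q2^n .
\]
The elements of the sets $S$ are its \emph{scales}. Passing to a subfamily, or adding one function to all members, preserves the definition. We record two further properties.

First, there is $C_1=C_1(C_0)\geq1$ such that $(\psi_Sg)$ is a $(t,C_1Q)$-tree for every composition $g$ of blocks, once all scales are shifted by $\lfloor\log_2|g'(0)|\rfloor$.

Second, suppose that all scales are at least $-KL$, where $K\geq1$, and that $Q\leq e^L$ and $t\leq\tau L$ with $\tau\leq1/2$. Then for every $\xi$,
\begin{equation}\label{eq:count}
\#\{S:|\psi_S'(0)-\xi|\leq e^{KL}\}\leq\exp\bigl(O(\tau\log(K/\tau))L\bigr).
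\end{equation}
Indeed, these sets $S$ agree outside a range of $O(KL)$ scales.

\begin{lemma}\label{lem:product}
Let $(\psi_S)$ and $(\tilde\psi_{\tilde S})$ be $(t,Q)$-trees with $Q\geq2$. The pairs $(S,\tilde S)$ can be partitioned into classes $\mathcal C$, depending only on $Q$ and the index sets, with the following properties. On each class, $(\psi_S-\tilde\psi_{\tilde S})$ is a $(2t,2Q)$-tree whose scales are among the original ones. Moreover, for all coefficients $a,\tilde a$,
\[
\sum_{\mathcal C}\|a\otimes\tilde a\|_{\ell^2(\mathcal C)}\leq Q^{20t}\|a\|_2\|\tilde a\|_2 .
\]
\end{lemma}

\begin{proof}
Let $q=\lceil\log_2(2Q^2)\rceil$. Call an element of $S$ or $\tilde S$ \emph{matched} if it is within $q$ of an element of the other set. Let $C\subset S$ and $\tilde C\subset\tilde S$ be the matched parts. List the unmatched elements as $m_1>m_2>\cdots$. The \emph{pattern} of the pair records, for each $i$, which set $m_i$ belongs to and its residue modulo $q+1$. A class consists of the pairs with given $C$, $\tilde C$ and pattern. We index its members by the sets $\{m_i\}$.

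Take two members $(S,\tilde S)$ and $(S',\tilde S')$ of a class, and let $i$ be the first place where their lists differ. By symmetry, assume that $n=m_i>m_i'$ and that this entry belongs to the first set. Then $m_i'<n-q$ and $\max(S\triangle S')=n$. Every element of $\tilde S\triangle\tilde S'$ occurs after place $i$ in one of the lists. It is less than $n-q$: in the first list because $n$ is unmatched, and in the second because it is less than $m_i'$. Since $Q2^{-q}\leq(2Q)^{-1}$, the class is a $(2t,2Q)$-tree.

Put $\alpha_C^2=\sum_{S\supset C}|a_S|^2$, so that $\sum_C\alpha_C^2\leq2^t\|a\|_2^2$, and define $\tilde\alpha_{\tilde C}$ in the same way. A class contributes at most $\alpha_C\tilde\alpha_{\tilde C}$. Each of $C,\tilde C$ lies in the $q$-neighbourhood of the other, so each has at most $2^{(2q+1)t}$ partners. There are at most $(2q+3)^{2t}$ patterns. Schur's test bounds the sum by $(2q+3)^{2t}2^{(2q+2)t}\|a\|_2\|\tilde a\|_2$, which proves the claim.
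\end{proof}

\subsection{The downward induction}

\begin{proposition}\label{prop:key}
Let $c_4=\min\{c_1/20,c_3/2\}$. For every $k\geq4$ and $Q\geq2$ there is $\tau>0$ with the following property. Let $2\leq j\leq k$ and $s\leq kL$. Let $(\psi_S)$ be a $(\tau L,Q)$-tree with scales at least $-2kL$, whose members are phases of size at least $k_3L$. Then
\[
\Bigl|\E\int\sum_Sa_S\,\ee(\psi_Sf^{[j]})\,d\mu_s\Bigr|\leq e^{-c_4L}\|a\|_2 .
\]
\end{proposition}

\begin{proof}
Put $L_n=10^nL$, $t_n=4^n\tau L$ and $Q_n=(4C_1^3)^nQ$. Fix a number $M$ bounding all $|\psi_S'|$. Let $(*)_n$ be the assertion of the proposition with block length $L_n$, for $(t_n,Q_n)$-trees whose members have derivatives bounded by $M$. It is vacuous once $k_3L_n>\log M$. We show that $(*)_{n+1}$ implies $(*)_n$, with no condition depending on $M$ or $n$.

From now on write $L$ for $L_n$ and $L'=10L$, and assume $\|a\|_2=1$. We write $o(1)$ for a quantity that can be made arbitrarily small, uniformly in $n$, by taking $\tau$ and $\epsilon$ small and the initial length large. Since $(n+1)4^n\leq10^n$, each use of Lemma~\ref{lem:product} or of \eqref{eq:count} below costs a factor $e^{o(1)L}$. We may also assume that $Q_{n+1}^2\leq e^L$.

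\medskip\noindent\textbf{Step 1: phases of moderate size.}
Let $k_*=10k_3+2k+15$. By \eqref{eq:count}, at most $e^{o(1)L}$ members have size at most $k_*L$. By Lemma~\ref{lem:base}, with $k_*$ in place of $k$, they contribute at most $e^{(o(1)-c_3)L}$. Discard them.

Condition on the first $j-2$ blocks and absorb them into the $\psi_S$. All sizes are now at least $(10k_3+15)L$. It remains to estimate
\[
X=\Bigl|\int\E_f\sum_Sa_S\,\ee(\psi_Sf)\,d\mu_s\Bigr|,\qquad f=f^{[2]}.
\]

\medskip\noindent\textbf{Step 2: passing to longer blocks.}
Apply Cauchy--Schwarz, and then \eqref{eq:dom} with three blocks of length $L'$. Call the first of these $g$ and the composition of the other two $h$, and put $\mathfrak m=\E h_\#\mu_{s+3L'}$. We obtain
\begin{equation}\label{eq:square}
X^2\leq e^{3\epsilon L'}\,\E_{f,\tilde f,g}\int\sum_{S,\tilde S}a_S\overline{a_{\tilde S}}\,\ee(\Theta_{S,\tilde S})\,d\mathfrak m,
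\qquad\Theta_{S,\tilde S}=(\psi_Sf-\psi_{\tilde S}\tilde f)\circ g .
\end{equation}
Apply Lemma~\ref{lem:product} to $(\psi_Sf)$ and $(\psi_{\tilde S}\tilde f)$. On each class $\mathcal C$ the functions $\Theta_{S,\tilde S}$ form a tree.

These trees, and those obtained from them by one more use of Lemma~\ref{lem:product}, are $(t_{n+1},Q_{n+1})$-trees. Their scales are at least $-2kL-2(k+10)L\geq-2kL'$, and their members have derivatives bounded by $M$. Also $s+3L'\leq kL'$. So $(*)_{n+1}$ bounds integrals against $\mathfrak m$ for any subfamily consisting of phases of size at least $k_3L'$.

By Lemma~\ref{lem:res}, $\Theta_{S,\tilde S}$ is such a phase unless the pair $(S,\tilde S)$ is resonant. The non-resonant pairs therefore contribute at most $e^{o(1)L-c_4L'}$ to \eqref{eq:square}.

\medskip\noindent\textbf{Step 3: resonant pairs.}
We claim that for each class $\mathcal C$ and all coefficients $b$,
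\begin{equation}\label{eq:paley}
\int\Bigl|\sum_{V\in\mathcal C}b_V\,\ee(\Theta_V)\Bigr|^2d\mathfrak m\leq e^{o(1)L}\|b\|_2^2 .
\end{equation}
For $V\neq V'$ we have $\Theta_V-\Theta_{V'}=\psi g$ with $|N\psi|\leq Q_{n+1}^2$. By \eqref{eq:restore} this difference is a phase. By \eqref{eq:count}, for each $V$ there are at most $e^{o(1)L}$ indices $V'$ for which its size is less than $k_3L'$. Schur's test bounds these terms and the diagonal. The remaining terms are bounded by Lemma~\ref{lem:product} and $(*)_{n+1}$. This proves \eqref{eq:paley}.

By \eqref{eq:paley} and Cauchy--Schwarz, the resonant pairs contribute at most
\[
e^{o(1)L}\,\E\sum_{\mathcal C}\bigl\|(a\otimes\bar a)\mathbf 1_{\mathrm{resonant}}\bigr\|_{\ell^2(\mathcal C)}
\]
to \eqref{eq:square}. The partition depends on $f,\tilde f$ only through the two shifts of the scales, so there are at most $L^2$ possible partitions. We sum over all of them. Each fixed pair is resonant with probability at most $e^{-c_1L/3}$. So for a fixed partition the expectation is at most $e^{-c_1L/6}\sum_{\mathcal C}\|a\otimes\bar a\|_{\ell^2(\mathcal C)}$. Altogether,
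\[
X^2\leq e^{o(1)L}\bigl(e^{-10c_4L}+e^{-c_1L/6}\bigr).
\]
Each of $5c_4$, $c_1/12$ and $c_3$ exceeds $c_4$. Together with Step 1, this proves $(*)_n$.
\end{proof}

\subsection{Separated frequency bands}
Given $k\geq4$ and $L$, put
\begin{equation}\label{eq:model}
\tilde\mu=\E f^{[k]}_\#\mu_{kL},\qquad\text{so that}\qquad\mu_0\leq e^{k\epsilon L}\tilde\mu,\quad\|\tilde\mu\|\leq1 .
\end{equation}
Let $1\leq R\leq e^{(k-4)L}$, and let $g$ consist of the first $\lceil L^{-1}\log R\rceil+1$ blocks. At least two blocks remain, and
\begin{equation}\label{eq:window}
e^{-5L/2}\leq R|g'|\leq e^{-L}.
\end{equation}

\begin{proposition}\label{prop:orth}
Let $k_4=k_3+3$. For every $k\geq4$ there is $\tau=\tau(k)\in(0,1)$ with the following property. Let $1\leq R\leq e^{(k-4)L}$ be a power of two, and let $\Lambda,\tilde\Lambda$ be finite $\tau L$-lacunary sets. Let $(v_j)_{j\in\Lambda}$ and $(\tilde v_l)_{l\in\tilde\Lambda}$ have spectra in $[-R,R]$, with $\sum|v_j|^2\leq1$ and $\sum|\tilde v_l|^2\leq1$ everywhere. Then for every set $\mathcal E$ of pairs with $|j-l|\geq e^{k_4L}$,
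\[
\Bigl|\sum_{(j,l)\in\mathcal E}\int\ee((j-l)Rx)\,v_j(x)\overline{\tilde v_l(x)}\,d\tilde\mu(x)\Bigr|\leq e^{-c_4L/2}.
\]
\end{proposition}

\begin{proof}
At the cost of a factor $e^{2\tau L}$, we may assume that $\Lambda,\tilde\Lambda$ are $\tau L$-trees. Condition on the map $g$ in \eqref{eq:window}. By Lemma~\ref{lem:product}, the functions $(j-l)Rg$ split into $(2\tau L,4C_1)$-trees with scales at least $-4L$.

Put $\beta=2\pi R(g-g(0))$, so that $\|\beta\|_{C^2}\lesssim e^{-L}$. Bernstein's inequality gives $v_j\circ g=\sum_pa_{j,p}\beta^p/p!$ with $\sum_j|a_{j,p}|^2\leq1$, and similarly for $\tilde v_l$. Each power $\beta^p$ can be written as $\frac12(\ee(\vartheta)+\ee(-\vartheta))$ with $\vartheta$ real and $|\vartheta'|,|\vartheta''|\leq1$. For $(j,l)\in\mathcal E$, the functions $(j-l)Rg\pm\vartheta$ are phases of size at least $k_3L$. Apply Proposition~\ref{prop:key} to each class and each term of the expansion. The total is $\lesssim e^{O(\tau)L-c_4L}$.
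\end{proof}

\section{Proof of the main technical theorem}\label{sec:tech}

Assume the hypotheses of Theorem~\ref{thm:tech}. Choose $d<\dim\mu$ with $\delta_0=d+d'-1>0$. We use the same $\epsilon$ for $\mu_0$ and $\nu_0$, and define $\tilde\mu$ by \eqref{eq:model}. Let $y_J$ be the left endpoint of $J$.

Fix an even function $\kappa\asymp(1+|x|)^{-2}$ with spectrum in $[-1,1]$, and put $\kappa_T(x)=T\kappa(Tx)$. Then $\kappa_T*\kappa_{T'}\lesssim\kappa_T$ for $T\leq T'$. Fix smooth even functions $0\leq\varphi,\tilde\varphi\leq1$ as follows. The function $\varphi$ is supported in $[-1,1]$ and $\sum_{j\in\Z}\varphi(\cdot-j)=1$. The function $\tilde\varphi$ is supported in $[-4,4]$ and equals $1$ on $[-2,2]$.

For a sequence $\psi=(\psi_i)$ of functions, put
\[
\|\psi\|_\Delta=\sup_t\sum_i\ \sup_{|t'-t|\leq\Delta}|\psi_i(t')| .
\]
This norm is translation invariant, so convolution with an $L^1$ kernel is bounded on it.

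\subsection{A Marstrand-type smoothing estimate}
The next proposition is a localized version, for $\tilde\mu$, of the main estimate of \cite{ARW}. As there, we apply the triangle inequality in $L^1$ over small cylinders and then average over their dilations.

\begin{proposition}\label{prop:smooth}
There is $C_2=C_2(d,d',\gamma)\geq1$ with the following property. Let $p\geq1$, $T\leq e^{(k-1)L}$, $\Delta\leq1$ and $T\Delta\geq e^{C_2p^2L}$. If each $\psi_i$ has spectrum in $\{T\leq|\xi|\leq4T\}$, then
\[
\sum_i\int\Bigl|\int\psi_i(x+y)\,d\tilde\mu(x)\Bigr|\,d\nu_0(y)\leq e^{-pL}\|\psi\|_\Delta .
\]
\end{proposition}

\begin{proof}
Let $u=\lceil(2p+k_2+6)/\delta_0\rceil$. Choose $j$ such that $r=e^{-jL}$ and $V=Tr$ satisfy $e^{uL}\leq V<e^{(u+1)L}$. Group the first $j$ blocks of $\tilde\mu$ as $g_0hg_1$. Here $g_1$ has $2u$ blocks, and $h$ has the $O(u^2)$ blocks that Lemma~\ref{lem:dilation} requires for precision $e^{-2uL}$. If $C_2$ is large, this is possible and $|g_0(I)|\leq\Delta$. At least $u+1$ blocks remain. Fix $g_0,g_1$, and put
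\[
\mathfrak m=\E f^{[k-j]}_\#\mu_{kL},\qquad\theta_h=(g_0hg_1)_\#\mathfrak m .
\]

\medskip\noindent\textbf{Step 1: averaging over dilations.}
We claim that
\begin{equation}\label{eq:avg}
\E_h|\widehat{\theta_h}(\xi)|^2\leq e^{(k_2+1)L}V^{-d}\qquad(T/2\leq|\xi|\leq8T).
\end{equation}
Let $z=(g_1-g_1(0))/g_1'(0)$, $\vartheta=z_\#\mathfrak m$ and $\lambda=(g_0hg_1)'(0)$. Up to a constant, $g_0hg_1=\lambda z+O(re^{-2uL})$. Hence $|\widehat{\theta_h}(\xi)|\leq|\widehat\vartheta(\lambda\xi)|+O(e^{2L}/V)$.

We have $Ve^{-k\epsilon L}/2\leq|\lambda\xi|\leq8V$. By Lemma~\ref{lem:dilation}, $\lambda\xi$ falls in any given unit interval with probability $\lesssim e^{(k_2+k\epsilon)L}/V$. By \eqref{eq:L2} and \eqref{eq:frost},
\[
\sum_{|n|\leq9V}\ \sup_{[n,n+1]}|\widehat\vartheta|^2\lesssim\int_{-10V}^{10V}\bigl(|\widehat\vartheta|^2+|\widehat\vartheta'|^2\bigr)\lesssim e^{3k\epsilon L}V^{1-d}.
\]
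These estimates give \eqref{eq:avg}.

\medskip\noindent\textbf{Step 2: summing over cells.}
Let $R$ be the power of two with $R\leq1/r<2R$. There are functions $G_i$ of modulus one, independent of the blocks, such that the left side of the proposition equals
\[
\E\sum_i\sum_{J\in\cD_R}\int\psi_i\,d\eta_{i,J},\qquad\eta_{i,J}=\theta_h*(G_i\nu_J).
\]
The measure $\eta_{i,J}$ is supported on an interval of length $O(r)$ within $O(\Delta)$ of $t_J=g_0(0)+y_J$. Put
\[
\beta_{i,J}=\sup_t|\psi_i(t)|(1+|t-t_J|/\Delta)^{-2}.
\]
These numbers do not depend on $h$, and $\sum_i\beta_{i,J}\lesssim\|\psi\|_\Delta$.

Let $K_T$ be an even Schwartz kernel at scale $1/T$ whose Fourier transform equals $1$ on the spectra of the $\psi_i$ and is supported in $\{T/2\leq|\xi|\leq8T\}$. Use Cauchy--Schwarz near the support of $\eta_{i,J}$, and the decay of $K_T$ away from it. This gives
\[
\Bigl|\int\psi_i\,d\eta_{i,J}\Bigr|\lesssim\beta_{i,J}\bigl(r^{1/2}\|K_T*\eta_{i,J}\|_2+V^{-1}\nu_0(J)\bigr).
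\]
By \eqref{eq:avg} and \eqref{eq:L2},
\[
\E_h\,r\|K_T*\eta_{i,J}\|_2^2\lesssim e^{(k_2+1)L}V^{1-d}\,\nu_0(J)\sup_{|B|=1/T}\nu_J(B).
\]
Sum over $i$. Then sum over $J$, using Cauchy--Schwarz and condition (A) with $U=T/R\leq R$. The result is $\lesssim(e^{(k_2+2)L/2}V^{-\delta_0/2}+V^{-1})\|\psi\|_\Delta$, which suffices by the choice of $u$.
\end{proof}

\subsection{Pieces with small local Fourier transform}
We next show that Plancherel's theorem may be used as though $\tilde\mu$ were smooth at scale $1/T$. The use of Cauchy--Schwarz here is in the spirit of linearity testing \cite{BLR}.

\begin{lemma}\label{lem:test}
Let $T\leq W\leq e^{(k-2)L}$ be powers of two, let $\Delta\leq1$ and let $T\Delta\geq e^{C_2p^2L}$. For $J\in\cD_T$ let $m_{J,i}$ be smooth functions supported in $[-4W,4W]$, with
\[
|m_{J,i}|+T^2|m_{J,i}''|\lesssim\nu_0(J),\qquad\sum_J\sup_i\|m_{J,i}\|_\infty\leq a .
\]
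Let $F_i$ be Hilbert space valued functions with $\sum_i|F_i|^2\lesssim1$ everywhere. Then
\[
\sum_i\int\Bigl|\sum_Jm_{J,i}(D)F_i(x+y_J)\Bigr|^2d\tilde\mu(x)\lesssim a+(W/T)^3e^{-pL}\bigl\|(|F_i|^2)\bigr\|_\Delta .
\]
\end{lemma}

\begin{proof}
Omit the $J$ with $\nu_0(J)=0$. Put $U_{J,i}=|m_{J,i}(D)F_i|^2$ and $a_J=\sup_i\|m_{J,i}\|_\infty+a\nu_0(J)$. By Cauchy--Schwarz, the left side is at most
\begin{equation}\label{eq:CS}
2a\sum_Ja_J^{-1}\sum_i\int U_{J,i}(x+y_J)\,d\tilde\mu(x).
\end{equation}
Split $U_{J,i}$ into its low part $\tilde\varphi(D/T)U_{J,i}$ and the remaining high part.

The low part is $O(U_{J,i}*\kappa_T)$. By Plancherel and duality, a multiplier $m(D)$ has norm $\lesssim\|m\|_\infty+T\|m'\|_\infty$ on $L^2$ with weight $(1+T^2x^2)^{-1}$. Since $\|m'\|_\infty^2\lesssim\|m\|_\infty\|m''\|_\infty$, we get
\[
U_{J,i}*\kappa_T\lesssim a_J\,\nu_0(J)\,|F_i|^2*\kappa_T .
\]
So the low parts contribute $O(a)$ to \eqref{eq:CS}.

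For the high parts, put $F_i^\flat=\tilde\varphi(D/2W)F_i$. For every $y\in J$,
\[
m_{J,i}(D)F_i(x+y_J)=\int K(h)F_i^\flat(x+y+h)\,dh,\qquad|K|\lesssim\nu_0(J)\frac WT\kappa_T,
\]
where $K$ depends on $J,i,y$ but not on $x$. Let $\psi_{i,h,h'}$ be the high part of $\langle F_i^\flat(\cdot+h),F_i^\flat(\cdot+h')\rangle$. This function does not depend on $J$. Average over $y$ with respect to $\nu_J/\nu_0(J)$, and use $a\nu_0(J)\leq a_J$. The high parts contribute
\[
\lesssim\Bigl(\frac WT\Bigr)^2\iint\kappa_T(h)\kappa_T(h')\sum_i\int\Bigl|\int\psi_{i,h,h'}(x+y)\,d\tilde\mu(x)\Bigr|\,d\nu_0(y)\,dh\,dh' .
\]
For each $h,h'$, the sequence $(\psi_{i,h,h'})_i$ is a sum of $O(W/T)$ Littlewood--Paley pieces, with spectra in $\{T'\leq|\xi|\leq4T'\}$ for $2T\leq T'\leq8W$. Each piece has norm $\lesssim\|(|F_i|^2)\|_\Delta$. Apply Proposition~\ref{prop:smooth} to each of them.
\end{proof}

\subsection{Choice of parameters and conclusion of proof}
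We choose the constants in the following order.
\begin{itemize}
\item $p\geq6k_4+4$ is large in terms of $A,k_4,C_2$, as specified in Step 4.
\item $p'=3C_2p^2+2k_4+2$.
\item $k$ is an integer with $k-k_4-4\geq C_2(p^2+p'^2)+1$.
\item $\tau=\tau(k)$ is given by Proposition~\ref{prop:orth}, and $\alpha=\tau/(10Ak)$.
\item $\epsilon$ is any positive number that is small in terms of all of these.
\end{itemize}
Since $\|\mu*\nu-\mu_0*\nu_0\|\leq2\epsilon$, it suffices to prove that $\mu_0*\nu_0\ll\Leb^1$.

Let $R_n=2^{\lfloor(1+\alpha)^n\rfloor}$, with $n$ large. For $J\in\cD_{R_n}$ take $\Lambda_J$ from condition (B), and put
\[
\chi_J(\xi)=\sum_{j\in\Lambda_J}\varphi(\xi/R_n-j),\qquad\Sigma_n=\sum_{J\in\cD_{R_n}}\widehat{\nu_J}\,\chi_J .
\]
Then $\|\Sigma_n-\widehat{\nu_0}\|_\infty\leq R_n^{-\alpha}$. By a \emph{test function} we mean a Schwartz function with compact spectrum. We will find $c>0$ such that every test function $\phi$ with $|\phi|\leq1$ satisfies
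\begin{equation}\label{eq:goal}
\Bigl|\int u\,d\mu_0\Bigr|\lesssim R_n^{-c},\qquad u=(\Sigma_{n+1}-\Sigma_n)(D)\phi .
\end{equation}

Write $R=R_n$ and $R'=R_{n+1}$, so that $R'/R\leq4R^\alpha$. Let $L=\log R/(k-k_4-4)$. Let $M$ and $K$ be the least powers of two that are at least $e^{k_4L}$ and $e^{C_2p^2L}$, respectively. Put
\[
W=MR,\qquad T=R/K,\qquad H=e^{pL/2}.
\]
Then $W\leq e^{(k-2)L}$ and $T\geq e^{C_2p'^2L}$. We will also use that, for every $V>0$,
\begin{equation}\label{eq:bessel}
\sum_{i\in\Z}|\tilde\varphi(D/V-i)\phi|^2\lesssim|\phi|^2*\kappa_V .
\end{equation}
This follows from Parseval's identity, applied to the periodization of $\phi$ times a Schwartz window.

\medskip\noindent\textbf{Step 1: the increment.}
We have $\Sigma_{n+1}-\Sigma_n=\sum_{J\in\cD_R}\ee(\xi y_J)m_J(\xi)$, where
\[
\ee(\xi y_J)m_J=\sum_{J'\subset J}\widehat{\nu_{J'}}\chi_{J'}-\widehat{\nu_J}\chi_J
=\widehat{\nu_J}(1-\chi_J)-\sum_{J'\subset J}\widehat{\nu_{J'}}(1-\chi_{J'})
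\]
and $J'$ runs over $\cD_{R'}$. Hence
\begin{equation}\label{eq:mJ}
|m_J|+R|m_J'|+R^2|m_J''|\lesssim\nu_0(J),\qquad\sum_J\|m_J\|_\infty\leq2R^{-\alpha}.
\end{equation}
Consider the $j$ for which $\varphi(\cdot/R-j)m_J\not\equiv0$. They are covered by at most $R^{3\alpha}$ translates of the sets $\Lambda_J$ and $(R'/R)\Lambda_{J'}$. So they form a $t$-lacunary set with $t=5A\alpha\log R\leq\tau L$.

\medskip\noindent\textbf{Step 2: separating distant frequencies.}
Use the partition of unity $\varphi(\cdot/R-j)$ to write
\[
m_J(D)\phi(x+y_J)=\sum_j\ee(jRx)\,v_{J,j}(x),
\]
where $v_{J,j}$ has spectrum in $[-R,R]$. The kernel of $\varphi(\cdot/R-j)m_J$ is $O(\nu_0(J)\kappa_R)$. So \eqref{eq:bessel} gives $\sum_j|v_{J,j}|^2\lesssim\nu_0(J)^2$.

Let $u_i$ be the part of $u$ coming from $iM\leq j<(i+1)M$. Apply Proposition~\ref{prop:orth} for each pair of intervals in $\cD_R$, to the pairs $(j,l)$ whose groups $i$ are neither equal nor adjacent. We get
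\begin{equation}\label{eq:sep}
\int|u|^2\,d\tilde\mu\leq3\sum_i\int|u_i|^2\,d\tilde\mu+O(e^{-c_4L/2}).
\end{equation}
Put $\phi_i=\ee(-iW\cdot)\,\tilde\varphi(D/W-i)\phi$, so that $\sum_i|\phi_i|^2\lesssim1$. Then
\[
|u_i(x)|=\Bigl|\sum_Jm_{J,i}(D)\phi_i(x+y_J)\Bigr|,\qquad
m_{J,i}(\xi)=\ee(iWy_J)\,m_J(\xi+iW)\sum_{0\leq j<M}\varphi(\xi/R-j).
\]

The number of groups is not bounded, so the norm $\|(|\phi_i|^2)\|_{1/T}$ in Lemma~\ref{lem:test} may be too large. We therefore put
\[
b_i=|\phi_i|^2*\kappa_T,\qquad Z_i=\{|\phi_i|^2>Hb_i\},
\]
and split $\phi_i$ into its parts off $Z_i$ and on $Z_i$. Note that $\sum_ib_i\lesssim1$, and that each $b_i$ is constant up to a bounded factor on intervals of length $1/T$.

\medskip\noindent\textbf{Step 3: the part off $Z_i$.}
The functions $F_i=\phi_i\mathbf 1_{Z_i^c}$ satisfy $\|(|F_i|^2)\|_{1/T}\lesssim H$. Apply Lemma~\ref{lem:test} with $(R,W,1/T)$ in place of $(T,W,\Delta)$. By \eqref{eq:mJ}, the contribution to $\sum_i\int|u_i|^2d\tilde\mu$ is
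\[
\lesssim R^{-\alpha}+M^3e^{-pL}H\lesssim R^{-\alpha}+e^{-L}.
\]

\medskip\noindent\textbf{Step 4: the part on $Z_i$.}
Let $G_i=\kappa_R*(|\phi_i|\mathbf 1_{Z_i})$, and regard $G=(G_i)$ as a single $\ell^2$-valued function. It is bounded by $O(1)$ and has spectrum in $[-R,R]$. The kernel of $m_{J,i}$ is $O(M\nu_0(J)\kappa_R)$. So the contribution of this part is
\begin{equation}\label{eq:spiky}
\lesssim M^2\int\Bigl|\int G(x+y)\,d\nu_0(y)\Bigr|^2d\tilde\mu(x).
\end{equation}
By Chebyshev's inequality, $Z_i$ has density $O(1/H)$ in every interval of length $1/T$. Therefore $(\kappa_T*G_i)^2\lesssim b_i\cdot(\kappa_T*\mathbf 1_{Z_i})\lesssim b_i/H$, and so
\begin{equation}\label{eq:thin}
|\kappa_T*G|\lesssim H^{-1/2}.
\end{equation}

The inner integral in \eqref{eq:spiky} equals $\sum_{J\in\cD_T}n_J(D)G(x+y_J)$, where
\[
n_J(\xi)=\tilde\varphi(\xi/R)\,\ee(-\xi y_J)\,\widehat{\nu_J}(\xi).
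\]
Use condition (B) at scale $T$, with the exponent $\alpha'\in[1/k,1]$ given by $T^{\alpha'}=M^3$. It provides $t'$-lacunary sets $\Lambda_J'$ with $t'=3A\log M\leq4Ak_4L$. Let $\chi_J'=\sum_{j\in\Lambda_J'}\varphi(\cdot/T-j)$.

Apply Lemma~\ref{lem:test} to the multipliers $n_J(1-\chi_J')$ and the single function $G$, with $(T,R,1,p')$ in place of $(T,W,\Delta,p)$. They contribute
\[
\lesssim M^2(M^{-3}+K^3e^{-p'L})\lesssim e^{-L}
\]
to \eqref{eq:spiky}.

For $n_J\chi_J'$, only the $j\in\Lambda_J'$ with $|j|\leq5K$ matter. The index sets of the points of a $t'$-tree in this range agree outside $\log_2K+6$ scales. So the number of these $j$ is at most
\[
e^{t'}\sum_{l\leq t'}\binom{\log_2K+6}{l}\leq p^{CL},
\]
where $C$ depends only on $A,k_4,C_2$. The kernel of $n_J\chi_J'$ is therefore $O(p^{CL}\nu_0(J)\kappa_T)$. By \eqref{eq:thin}, these multipliers contribute $\lesssim M^2p^{2CL}e^{-pL/2}$ to \eqref{eq:spiky}. We choose $p$ so large that $p/2\geq2C\log p+2k_4+1$. This contribution is then $O(e^{-L})$.

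\medskip\noindent\textbf{Step 5: conclusion.}
By \eqref{eq:model}, \eqref{eq:sep} and Steps 3 and 4,
\[
\Bigl|\int u\,d\mu_0\Bigr|^2\leq e^{k\epsilon L}\int|u|^2\,d\tilde\mu\lesssim e^{k\epsilon L}\bigl(R^{-\alpha}+e^{-c_4L/2}\bigr).
\]
This proves \eqref{eq:goal}.

Now fix $n$ and let $\phi$ be any test function. Expand $(\widehat{\nu_J}\chi_J)(D)\phi$ as in Step 2. By \eqref{eq:bessel}, its coefficients satisfy $\sum_j|v_j|^2\lesssim R\,\nu_0(J)^2\|\phi\|_2^2$. Bound its norm in $L^2(\tilde\mu)$, using Proposition~\ref{prop:orth} for distant pairs and Schur's test for the others. This gives
\[
\Bigl|\int\Sigma_n(D)\phi\,d\mu_0\Bigr|\lesssim_n\|\phi\|_2 .
\]
So there is $\rho_n\in L^2(\R)$ with $\int\phi\rho_n=\int\Sigma_n(D)\phi\,d\mu_0$ for all test functions. By \eqref{eq:goal}, $\|\rho_{n+1}-\rho_n\|_1\lesssim R_n^{-c}$, which is summable. Since $\Sigma_n\to\widehat{\nu_0}$ uniformly, we have $\int\phi\rho_n\to\int\phi\,d(\mu_0*\nu_0)$. Hence, for large $n_0$,
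\[
\mu_0*\nu_0=\rho_{n_0}+\sum_{n\geq n_0}(\rho_{n+1}-\rho_n)\in L^2+L^1 .
\]
This proves Theorem~\ref{thm:tech}.\qed

\section{Absolute continuity of convolutions}\label{sec:conv}

We prove Theorem~\ref{thm:main} by verifying conditions (A) and (B) in its two cases.

\subsection{Nonlinear ergodic second factor}
Choose $1-\dim\mu<d'<\dim\nu$. Given $\epsilon$, apply Sections~\ref{sec:prelim}--\ref{sec:lac} to $\nu$, with $d'$ in place of $d$ and a much smaller $\epsilon'$ in place of $\epsilon$. This defines the measures $\nu_s$, and in particular $\nu_0$. In this subsection the blocks and constants are those of $\nu$.

\medskip\noindent\textbf{Condition (A).}
Take $L=\log R$ and use \eqref{eq:dom} with two blocks $f_1,f_2$. If $|B|=1/(RU)$, then $|f_1^{-1}(B)|\leq R^{\epsilon'}/U$. So \eqref{G2} gives
\[
\nu_J(B)\leq R^{4\epsilon'}U^{-d'}\,\PP(f_1(I)\cap J\neq\emptyset).
\]
These probabilities sum to at most $2$, and (A) follows.

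\medskip\noindent\textbf{Condition (B).}
Take $L=4\alpha c_4^{-1}\log R$ and $k=\lceil1/\epsilon\rceil+4$, so that $R\leq e^{(k-4)L}$. Let $g$ be as in \eqref{eq:window}, and let $E_J$ be the event that $g(I)$ meets $J$. Put
\[
w_J=\PP(E_J),\qquad\tilde\nu_J=\E\,\mathbf 1_{E_J}f^{[k]}_\#\nu_{kL}.
\]
Then $\sum_Jw_J\leq2$ and $\nu_J\leq e^{k\epsilon'L}\tilde\nu_J$. Proposition~\ref{prop:key}, applied to the single phase $\xi g$, shows that $|\widehat{\tilde\nu_J}(\xi)|\leq e^{-c_4L}w_J$ for $|\xi|\geq Re^{k_4L}$.

Let $\xi_1,\dots,\xi_m$ be $Re^{k_4L}$-separated, where $m=\lfloor e^{c_4L}\rfloor$. The Gram matrix of the functions $\ee(\xi_l\,\cdot)$ in $L^2(\tilde\nu_J)$ has norm at most $2w_J$. By duality,
\[
\sum_l|\widehat{\nu_J}(\xi_l)|^2\leq2e^{2k\epsilon'L}w_J^2 .
\]
So the set $\{|\widehat{\nu_J}|>e^{-c_4L/3}w_J\}$ contains fewer than $m$ such separated points. Let $\Lambda_J$ consist of the $j$ for which this set meets $[(j-1)R,(j+1)R]$. Then $|\Lambda_J|\leq e^{(k_4+2)L}$. Since $2e^{-c_4L/3}\leq R^{-\alpha}$, condition (B) holds with $A=4(k_4+2)/c_4$, which is independent of $\epsilon$.

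\subsection{Uniformly spread second factor}
Let $d'=\dim\nu$.

\medskip\noindent\textbf{Condition (A).}
By Egorov's theorem, there is a set of measure at least $1-\epsilon$ on which
\[
r^{d'+\epsilon/4}\leq\nu(B(x,r))\leq r^{d'-\epsilon/4}
\]
for all $r$ below a fixed threshold. Let $\nu_0$ be the restriction of $\nu$ to this set. It charges $O(R^{d'+\epsilon/4})$ intervals of $\cD_R$, and each supremum in (A) is at most $(RU)^{-d'+\epsilon/4}$. This proves (A).

\medskip\noindent\textbf{Condition (B).}
Fix a small $\rho>0$. A \emph{configuration of depth $0$} is a point. A \emph{configuration of depth $D+1$} is the union of two disjoint configurations of depth $D$ whose diameters are at most $\rho$ times the distance between them.

For $J\in\cD_R$ let $\nu^J=e^{-R\operatorname{dist}(\cdot,J)}\nu$ and $w_J=\|\nu^J\|$. Then $\nu_J\leq\nu^J$ and $\sum_Jw_J\lesssim1$.

\begin{lemma}\label{lem:gram}
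There are $\rho,c>0$, depending only on $\nu$, such that for large $R$ and every $R$-separated configuration $\Gamma$ of depth $D$,
\[
\int\Bigl|\sum_{\xi\in\Gamma}a_\xi\,\ee(\xi x)\Bigr|^2d\nu^J(x)\leq(2-c)^Dw_J\|a\|_2^2 .
\]
\end{lemma}

\begin{proof}
The case $D=0$ is trivial. Assume the claim for depth $D$, and put $X^2=(2-c)^Dw_J$. Let $\Gamma=\Gamma_0\cup\Gamma_1$ have depth $D+1$, and let $a^0,a^1$ be the corresponding parts of $a$. Choose $\xi_i\in\Gamma_i$ and put $\zeta=\xi_1-\xi_0$. Our sum has the same modulus as $F_0+\ee(\zeta\,\cdot)F_1$, where $F_i$ has frequencies in $\Gamma_i-\xi_i\subset[-\rho|\zeta|,\rho|\zeta|]$.

Decompose $\nu$ at scale $r=1/(10|\zeta|)$ as in the definition of uniformly spread measures. The weight defining $\nu^J$ varies by a bounded factor on each piece. So $\nu^J$ is a sum of measures $\theta$, supported on intervals of length $r$, with normalized variance $\gtrsim r^2$. Hence $|\widehat\theta(\zeta)|\leq(1-c')\|\theta\|$ for some $c'=c'(\nu)>0$. For constants $z_0,z_1$ this gives
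\[
\int|z_0+\ee(\zeta x)z_1|^2\,d\theta\leq(2-c')(|z_0|^2+|z_1|^2)\|\theta\| .
\]

On each piece, replace $F_i$ by its value at one point of that piece. The error at $x$ is at most $\int_{-r}^r|F_i'(x+h)|\,dh$. By the induction hypothesis, applied to $F_i'(\cdot+h)$, this error has norm at most $2\rho X\|a^i\|_2$ in $L^2(\nu^J)$. So our sum has norm at most $(\sqrt{2-c'}+O(\rho))X\|a\|_2$. Take $c=c'/2$ and $\rho$ small.
\end{proof}

\begin{lemma}\label{lem:whitney}
For each $0<\rho<1$ there is $C$ with the following property. A finite set $\Lambda\subset\Z$ containing no configuration of depth $D+1$ is a union of at most $C^D$ $D$-trees, all of whose scales $n$ satisfy $2^n\leq\operatorname{diam}\Lambda$.
\end{lemma}

\begin{proof}
If $D=0$, then $\Lambda$ has at most one point. Let $D\geq1$. By induction we may assume that $\Lambda$ contains a configuration of depth $D$. Let $\Gamma$ be one of least diameter, and fix $j_0\in\Gamma$.

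Cut each interval $j_0\pm[2^n,2^{n+1})$, $n\geq0$, into $m=\lceil2/\rho\rceil$ equal parts. Suppose that a part contains a configuration of depth $D$ from $\Lambda$. Then both it and $\Gamma$ have diameter at most $2^n/m$, and their distance is at least $2^{n-1}$. Together they form a configuration of depth $D+1$, which is impossible. So by induction, the intersection of $\Lambda$ with each part is a union of at most $C^{D-1}$ $(D-1)$-trees with scales less than $n$.

Number the parts of each interval, and the trees in each part. Fix the sign, the parity of $n$, and these two numbers. Take the union over $n$ of the selected trees, adding $n$ to their index sets. Two points belonging to $n>n'$ are at a distance between $2^{n-1}$ and $2^{n+1}$, so the union is a $D$-tree. Together with $\{j_0\}$ we have used at most $4mC^{D-1}+1$ trees. Take $C=4m+1$.
\end{proof}

Let $\Lambda_J$ be the set of $j$ for which some $\xi_j$ satisfies $|\xi_j-jR|\leq R$ and $|\widehat{\nu_J}(\xi_j)|>R^{-2\alpha}w_J$. The inequality in (B) holds for large $R$, so it remains to prove lacunarity.

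Suppose that $\Lambda_J$ contains, within one residue class modulo $10$, a configuration of depth $D$ with parameter $\rho/2$. The corresponding $\xi_j$ form an $R$-separated configuration with parameter $\rho$. By Lemma~\ref{lem:gram} and duality,
\[
2^DR^{-4\alpha}w_J^2\leq\sum_j|\widehat{\nu_J}(\xi_j)|^2\leq(2-c)^Dw_J^2 .
\]
Hence $D\lesssim\alpha\log R$. By Lemma~\ref{lem:whitney}, $\Lambda_J$ is $(A\alpha\log R)$-lacunary with $A=A(\nu)$. This proves (B), and completes the proof of Theorem~\ref{thm:main}.\qed

\section{Explicit examples}\label{sec:examples}

\subsection{Self-conformal and Ahlfors--David regular measures}
A non-atomic self-conformal measure $\nu$ of a finite $C^2$ system is exact dimensional by \cite{FH}. For small $r$ it is a convex combination of measures $(f_w)_\#\nu$ with $|f_w(I)|\leq r$ and $|f_w'|\asymp r$. These have variance $\asymp r^2$, so $\nu$ is uniformly spread.

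Let $\nu$ be Ahlfors--David regular of dimension $s>0$, that is, $\nu(B(x,r))\asymp r^s$ for $x$ in its support and $r\leq1$. It is exact dimensional. Partition the support into the Voronoi cells of a maximal $r/2$-separated subset. Each cell has diameter at most $r$ and mass $\gtrsim r^s$. For a small constant $c$, no interval of length $cr$ carries half of that mass. So $\nu$ is uniformly spread.

Finally, let $P$ be a Bernoulli measure with positive weights for a finite IFS, and suppose that $\cN$ is almost surely a function of $\omega^+$. The function $\cN$ is continuous, and the past and future are independent with full support. So $\cN$ does not depend on the past at all. Thus $\cN(\omega)=\Gamma(x(\omega))$, where $\Gamma=\lim_nNf_{a^n}$ for a fixed letter $a$. Let $h$ be a $C^2$ diffeomorphism with $Nh=\Gamma$. By \eqref{eq:chain} and \eqref{eq:Ninv}, we have $N(hf_b)=Nh$ on the attractor $K$, for every letter $b$. Hence $(hf_bh^{-1})''=0$ on $h(K)$, which says that the IFS is $C^2$-conjugate to linear.

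\subsection{The Gauss map}
\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
The maps $f_a(x)=1/(a+x)$, $a\geq1$, form an IFS on $[0,1]$. An ergodic $G$-invariant measure with finite Lyapunov exponent has $\int\log\omega_1\,dP<\infty$, and hence $H(\omega_1)<\infty$. If $q_{n-1},q_n$ are the last two continuants of $w$, then $|f_w'(x)|=(q_n+q_{n-1}x)^{-2}$. It follows that
\[
\cN(\omega)=\frac{-2y}{1+x(\omega)y},\qquad y=[0;\omega_0,\omega_{-1},\dots].
\]
So $\cN$ and $\omega^+$ together determine $\omega_0$. If $\cN$ is a function of $\omega^+$, then the entropy is zero, and so is the dimension. In (1) both dimensions are positive. Both measures are therefore nonlinear, and Theorem~\ref{thm:main}(i) applies.

In (2), compactness and invariance imply that the partial quotients on $X$ are bounded. By Bowen's formula and the variational principle (see \cite{GP}), $\dim_HX$ is the supremum of the dimensions of the ergodic measures on $X$. So $X$ and $tY$ carry measures to which Theorem~\ref{thm:main} applies. Their convolution is supported on $X+tY$.
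\end{proof}

\subsection{Perturbations of the middle-third Cantor set}
For $0<|\varepsilon|\leq1/24$, consider the system
\[
f_0(x)=\frac x3,\qquad f_1(x)=\frac23+\frac x3+\varepsilon x(1-x),
\]
whose equal-weight Bernoulli measure is treated in \cite{ARW}. Here $Nf_0=0$, $Nf_1=-2\varepsilon/f_1'$ and $7/24\leq f_1'\leq3/8$. By \eqref{eq:Ninv}, the function $-\cN/(2\varepsilon)$ takes values in $[0,6]$. It is at most $2$ when $\omega_0=0$, and at least $8/3$ when $\omega_0=1$. So $\cN$ determines $\omega_0$, and every ergodic measure of positive dimension is nonlinear.

Consequently, every ergodic measure of this system with dimension greater than $1-\log2/\log3$ has an absolutely continuous convolution with the middle-third Cantor measure. If its dimension is greater than $1/2$, its convolution with itself is absolutely continuous as well.

\end{document}
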